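\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\step}[1]{\smallskip\noindent$\rhd$ \textbf{\textsf{#1}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\begin{center}
{\LARGE\sffamily\bfseries The $\Phi^4_3$ measure on hyperbolic space\\[2mm] and its conformal boundary, at every coupling}
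\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{0.85\textwidth}\small
\textbf{\textsf{Abstract.}} We construct the $\Phi^4_3$ measure on three-dimensional hyperbolic space for every coupling constant and every mass above a finite threshold. It is isometry invariant and reflection positive, and its two-point function is asymptotic to $Ze^{-\Delta r}$. At any fixed coupling the exponent $\Delta$ takes all the values in $(1,\infty)$ as the mass varies. The rescaled correlation functions converge at infinity to those of a M\"obius covariant, reflection positive theory on the plane, which is never Gaussian. The same exponent governs uniqueness: there is one phase if $\Delta>2$, and there are uncountably many if $\Delta<2$.
\end{minipage}
\end{center}

\section{Introduction}

Let $\bbH=\{x=(\xi,z):\xi\in\bbR^2,\,z>0\}$ be hyperbolic space, with metric $z^{-2}|dx|^2$, distance $d$, volume $dV=z^{-3}dx$ and base point $o=(0,1)$. The $\Phi^4_3$ measure with coupling $\lambda>0$ and mass parameter $\mu\in\bbR$ has formal density
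\begin{equation}\label{EqFormal}
\exp\Big(-\int_\bbH\Big\{\tfrac12|\nabla\phi|^2+\tfrac12\big(\mu-\tfrac34\big)\phi^2+\tfrac\lambda4\phi^4\Big\}dV\Big).
\end{equation}
On a closed $3$-manifold such a measure was constructed by Bailleul, Dang, Ferdinand \& T\^o \cite{BDFT} as an invariant measure of a singular stochastic PDE, and Bailleul \cite{B} proved that this invariant measure is unique. His argument does not see the metric, and he asks how the measure reacts to curvature. For hyperbolic space physics makes a precise prediction. This space is the Euclidean form of anti-de Sitter space, and a field theory on it should induce a conformal theory at infinity, where $\phi$ leaves a trace of some scaling dimension $\Delta$ \cite{Witten,BBMS}. For the free field one has $\Delta=1+\sqrt{\mu+1/4}$, on the range $\mu>-1/4$. With an interaction $\Delta$ is an unknown function of $(\lambda,\mu)$, and the exact decay of the correlations has to be found before the boundary limit can even be written down. We prove the prediction for every value of $\lambda$.

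We define the measure from a cubic lattice. The substitution $\phi=z^{1/2}\psi$ turns \eqref{EqFormal} into a flat theory with coupling $\lambda/z$ and potential $\mu/z^2$. On $\epsilon\bbZ^3$, write $\int dx$ for $\epsilon^3\sum_x$, write $L_\epsilon\geq0$ for minus the nearest neighbour Laplacian, and let $\Gamma_T$ be the kernel of $(L_\epsilon+T)^{-1}$. A \emph{model} $(\Lambda,g,\sigma)$, with $g\geq0$, is the probability measure on lattice fields vanishing outside $\Lambda$ with density proportional to
\begin{equation}\label{EqModel}
\exp\Big(-\int\Big\{\tfrac12\psi L_\epsilon\psi+\tfrac g4\psi^4+\tfrac12\big(\sigma-3g\Gamma_0(0)+6g^2b\big)\psi^2\Big\}dx\Big),\qquad b=\frac{\log(z/\epsilon)}{16\pi^2}.
\end{equation}
We denote by $\langle\cdot\rangle$ its expectation, by $G$ the two-point function of $\psi$ and by $\sG$ that of $\phi$. The \emph{hyperbolic model} on a ball $\Lambda\Subset\bbH$ has $g=\lambda/z$ and $\sigma=\mu/z^2$. Let
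$$
\sC_\nu(r)=\frac{e^{-\nu r}}{4\pi\sinh r}
$$
be the Green function of $L_\bbH-1+\nu^2$, where $L_\bbH\geq0$ is minus the Laplace--Beltrami operator. Let $\mcI$ be the set of $\mu$ for which there are $\nu,K>0$ such that, for every ball $\Lambda$ and all small enough $\epsilon$,
\begin{equation}\label{EqPhase}
\sG^{\epsilon,\Lambda}(x,y)\leq K\,\sC_\nu\big(d(x,y)\big).
\end{equation}
For $\lambda=0$ this is the whole range $\mu>-1/4$. It is a weaker condition than finite susceptibility, since $\sC_\nu$ is integrable only for $\nu>1$.

\begin{thm}\label{ThmBulk}
For every $\lambda>0$ there is $\mu_*\in\bbR$ such that $\mcI=(\mu_*,\infty)$. The following holds for $\mu>\mu_*$.
\begin{itemize}
\item[(a)] There is a probability measure $\bbP$ on $\mathcal D'(\bbH)$, determined by its moments, such that
$$
\lim_{\Lambda\uparrow\bbH}\limsup_{\epsilon\to0}\big|\langle\phi(f_1)\cdots\phi(f_n)\rangle^{\epsilon,\Lambda}-\bbE[\phi(f_1)\cdots\phi(f_n)]\big|=0
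$$
for all test functions $f_i$. It is invariant under all the isometries of $\bbH$ and reflection positive with respect to every totally geodesic plane.
\item[(b)] There are $\Delta>1$ and $Z>0$ such that its two-point function satisfies $\sG\leq\sC_{\Delta-1}$ and $e^{\Delta r}\sG(r)\to Z$ as $r\to\infty$.
\item[(c)] The map $\mu\mapsto\Delta$ is continuous and non-decreasing from $(\mu_*,\infty)$ onto $(1,\infty)$.
\end{itemize}
\end{thm}

Fix a smooth radial probability density $\rho$ supported in the unit ball, and let $\phi_X$ be the average of $\phi$ against the copy of $\rho$ centred at $X\in\bbH$. Set
$$
\mcO_X=Z^{-1/2}\zeta^{-1}z_X^{-\Delta}\,\phi_X,\qquad \zeta=\int\rho\big(d(o,x)\big)\,z^\Delta\,dV(x).
$$

\begin{thm}\label{ThmBoundary}
Let $\lambda>0$ and $\mu>\mu_*$. For distinct points $\xi_1,\dots,\xi_n\in\bbR^2$ the limit
$$
\mcS_n(\xi_1,\dots,\xi_n)=\lim_{X_i\to(\xi_i,0)}\bbE[\mcO_{X_1}\cdots\mcO_{X_n}]
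$$
exists and does not depend on $\rho$. The functions $\mcS_n$ are continuous, symmetric, reflection positive and clustering, and
$$
\mcS_n(\gamma\xi_1,\dots,\gamma\xi_n)\prod_i|\gamma'(\xi_i)|^\Delta=\mcS_n(\xi_1,\dots,\xi_n)
$$
for every M\"obius map $\gamma$. One has $\mcS_2(\xi,\eta)=|\xi-\eta|^{-2\Delta}$, the odd functions vanish, and $\mcS_{2n}$ lies between $0$ and the value given by Wick's formula. The connected four-point function is not identically zero.
\end{thm}

So every coupling produces an interacting boundary theory of every dimension $\Delta>1$. To state the last result, call \emph{phase} any weak limit of tilted measures $\bbP^{h_j}\propto e^{\phi(h_j)}\bbP$, where the test functions $h_j$ are bounded by $1$ and their supports leave every compact set.

\begin{thm}\label{ThmPhases}
Let $\lambda>0$ and $\mu>\mu_*$. If $\Delta>2$, the only phase is $\bbP$. If $\Delta<2$, then for every small enough $m\in\bbR$ there is a phase in which $\phi_o$ has mean $m$, and it can be obtained with $\|h_j\|_\infty\to0$.
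\end{thm}

By Theorem \ref{ThmBulk} both cases occur at every coupling, and the susceptibility $\int\sG\,dV$ is finite exactly when $\Delta>2$. The symmetric measure $\bbP$ keeps exponentially decaying correlations at the transition and in a whole interval of masses beyond it. This is an effect of the curvature.

We prove Theorem \ref{ThmBulk} in Section \ref{SecBulk}, taking for granted a few lattice estimates. Reflection positivity gives a spectral representation of $\sG$. A decomposition of the random walks behind $\sG$ at their crossing of a plane shows that the bottom of the spectrum is an atom, and the boundary limit follows in Section \ref{SecBoundary}. At large coupling no expansion is available to show that this limit is not Gaussian. We argue instead that many walks crossing one ball create a potential which expels the next walk. Section \ref{SecPhases} deals with the phases. The lattice estimates are the subject of Section \ref{SecApriori}. A cubic lattice breaks almost all the isometries of $\bbH$, and Section \ref{SecUV} shows that they are restored in the limit.

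The earlier work on this question is of three kinds.
\begin{itemize}
\item[--] Bertola, Bros, Moschella \& Schaeffer \cite{BBMS} derived the boundary theory from axioms which assume both the bulk theory and its asymptotics.
\item[--] In perturbation theory the limit was studied by D\"utsch \& Rehren \cite{DR}. Loop corrections for the present model are computed in \cite{XS,CCS}.
\item[--] Gottschalk \& Thaler \cite{GT1} constructed boundary generating functionals for $P(\phi)_2$ with an interaction confined to a bounded region, and left the removal of this cut-off open. They later obtained triviality results for such functionals \cite{GT2,GT3}. We work with correlations at distinct boundary points instead; $\mcS_2$ is not locally integrable.
\end{itemize}
We know of no published non-perturbative construction of an interacting theory in this setting. In flat space $\Phi^4_3$ is classical \cite{FO,Park,BFS2}; see \cite{DHYZ} for its dynamics in infinite volume.

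Several of our tools are borrowed. The random walk representation is that of Brydges, Fr\"ohlich \& Spencer \cite{BFSp}. Proposition \ref{PropFlat} adapts the argument of Brydges, Fr\"ohlich \& Sokal \cite{BFS2}, also used in \cite{BD}, to a variable coupling. Lemma \ref{LemComparison} is an inequality of Simon--Lieb type \cite{Simon,Lieb}, and Lemma \ref{LemCrossing} is an analogue of Ancona's inequality \cite{Ancona}. The spectral representation is known in physics \cite{DF}. Section \ref{SecUV} combines Polchinski's flow \cite{Pol} with a change of measure, in the spirit of \cite{BG,GM}. Intermediate phases are known on hyperbolic graphs for the Ising model \cite{Wu} and for percolation \cite{Hutchcroft}.

Some questions are not settled here. We say nothing about $\mu\leq\mu_*$ or about uniqueness when $\Delta=2$. We do not prove that $\Delta$ is strictly increasing, nor that the boundary theory has a discrete spectrum of dimensions. We also do not study the stochastic quantization dynamics on $\bbH$.

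\medskip

\noindent\textbf{Notation} -- \emph{Balls are relatively compact in $\bbH$; they are both Euclidean and hyperbolic balls. Lattice kernels are viewed as functions that are constant on lattice cubes. Integrals and compositions involving $\psi$ and $G$ are taken with respect to $dx$, and those involving $\phi$ and $\sG$ with respect to $dV$. A test function in place of a point means that the point is integrated against it. The positive constants $K$ and $c$ never depend on $\epsilon$ and may change from line to line.}

\section{The measure and its two-point function}\label{SecBulk}

\subsection{Tools for the proof}

Every model is a ferromagnet of Simon--Griffiths type, so the Griffiths, FKG and GHS inequalities apply \cite{SG,FFS}. In particular the correlation functions are non-negative, and they decrease when $\sigma$ increases or $\Lambda$ shrinks.

Run the continuous time walk with generator $-L_\epsilon$ for a time distributed according to Lebesgue measure, and keep the paths from $x$ to $y$ that stay in $\Lambda$. This defines a measure $P_{xy}$, normalized so that its mass is the Dirichlet Green function. Let $\ell=\ell_\omega$ be the local time of a path $\omega$, with $\int\ell\,dx$ equal to its duration. A subscript $\omega$ means that $\sigma$ is replaced by $\sigma+2g\ell_\omega$. With $v$ the full coefficient of $\psi^2/2$ in \eqref{EqModel}, set $w(\omega)=\langle\exp(-\int(g\psi^2+g\ell+v)\ell\,dx)\rangle$. The random walk representation \cite{BFSp,FFS} reads
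\begin{equation}\label{EqRW}
\langle\psi_xF\rangle=\int dy\int P_{xy}(d\omega)\,w(\omega)\Big\langle\frac{\delta F}{\delta\psi_y}\Big\rangle_\omega .
\end{equation}
The weight of several paths is defined by adding their local times, so $w(\omega\omega')=w(\omega)w_\omega(\omega')$. Iterating \eqref{EqRW} gives
\begin{equation}\label{EqPairings}
\langle\psi_{x_1}\cdots\psi_{x_{2n}}\rangle=\sum_{\textrm{pairings}}\int w(\omega_1\cdots\omega_n)\prod_{k}P_{x_{i_k}x_{j_k}}(d\omega_k).
\end{equation}
As $G_\omega\leq G$, each term is at most $\prod_kG(x_{i_k},x_{j_k})$. This is the \emph{Gaussian bound}. Cutting a path and summing over its pieces, the last one first, gives in the same way
\begin{equation}\label{EqLocalTime}
\begin{split}
\int P_{xy}(d\omega)\,w(\omega)\,\ell(u)&\leq G(x,u)G(u,y),\\
\int P_{xy}(d\omega)\,w(\omega)\,\ell(u)\ell(v)&\leq G(u,v)\big\{G(x,u)G(v,y)+G(x,v)G(u,y)\big\}.
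\end{split}
\end{equation}

Let $U(x_1,\dots,x_4)\leq0$ be the connected four-point function. The skeleton inequalities \cite{BFS1} state that
\begin{equation}\label{EqSkeleton}
0\leq U+6\int g(u)\prod_{i=1}^4G(x_i,u)\,du\leq18\sum\iint g(u)g(v)\,G(x_i,u)G(x_j,u)G(u,v)^2G(v,x_k)G(v,x_l),
\end{equation}
with a sum over the three pairings $\{ij\}\{kl\}$. (One reduces a site-dependent coupling to a constant one by rescaling each spin.) We use once Aizenman's inequality \cite[Proposition 12.1]{Aizenman}, which is multilinear and so passes to the Simon--Griffiths class, see \cite{ADC}:
\begin{equation}\label{EqAizenman}
\textrm{Wick}(x_1,\dots,x_{2n})-\langle\psi_{x_1}\cdots\psi_{x_{2n}}\rangle\leq\tfrac32\sum_{i<j<k<l}|U(x_i,x_j,x_k,x_l)|\,\textrm{Wick}(\textrm{other points}).
\end{equation}

\begin{lem}\label{LemComparison}
Let a primed model be obtained by adding $W\geq0$ to $\sigma$ and restricting to $\Lambda'\subset\Lambda$. For $u\in\Lambda'$ set $(\mcW h)(u)=W(u)h(u)+\epsilon^{-2}\sum_{v\sim u,\,v\notin\Lambda'}h(v)$. Then for $x\in\Lambda'$
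$$
G(x,y)\leq G'(x,y)+(G'\mcW G)(x,y).
$$
For points in $\Lambda'$, the difference of the two $2n$-point functions is at most the sum of the Wick products in which one factor $G$ is replaced by $G'\mcW G$.
\end{lem}

\begin{proof}
Let $Q=\int g\ell\psi^2$. Griffiths' inequality gives $\langle e^{-Q};\psi_u^2\rangle\leq0$, so $\langle e^{-Q}\rangle$ increases with the potential. Hence $w\,e^{-\int W\ell}\leq w'$ for paths in $\Lambda'$. Kill the paths in \eqref{EqPairings} at rate $W$, and when they leave $\Lambda'$. The configurations without killing contribute at most the primed correlation. If some path is killed, sum first over the other paths and then over the part of this path after the killing time. What remains is a surviving path.
\end{proof}

The next three statements are proved in Sections \ref{SecApriori} and \ref{SecUV}, which use nothing from Sections \ref{SecBulk}--\ref{SecPhases} beyond the tools above.

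\begin{prop}\label{PropFlat}
Let $0\leq g\in C_c^\infty(\bbH)$, and let $G^T$ be the two-point function of the model on the whole lattice with coupling $g$ and constant $\sigma=T$. There are absolute constants $K,c$ and a constant $K_g$ such that, for $K_g^2\leq T\leq\epsilon^{-2}$,
$$
|G^T(x,y)-\Gamma_T(x-y)|\leq K_g\,e^{-c\sqrt T|x-y|},\qquad G^T(x,y)\leq K\,\frac{e^{-c\sqrt T|x-y|}}{|x-y|+\epsilon}.
$$
\end{prop}

Given balls $\Lambda\Subset B\Subset D$, pick $\chi\in C_c^\infty(D,[0,1])$ equal to $1$ on $B$. Pick also a continuous $\theta:\bbH\to[0,1]$ equal to $0$ on $\Lambda$ and to $1$ outside a compact subset of $B$. The \emph{padded model} of height $N$ is
$$
\big(D,\ \lambda\chi/z,\ (\mu+N\theta)/z^2\big).
$$
The isometries of $\bbH$ act on these data. Write $S(f)=\langle\phi(f_1)\cdots\phi(f_n)\rangle$.

\begin{prop}\label{PropApriori}
\emph{(i)} For each $\nu$, the bound \eqref{EqPhase} holds for all large enough $\mu$. Moreover $\sup_\Lambda\limsup_\epsilon\sup_x\int\sG^{\epsilon,\Lambda}(x,\cdot)^2dV\to0$ as $\mu\to\infty$.

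\emph{(ii)} Let $\mu\in\mcI$ and let $B$ be a ball. On each compact subset of $B\times B$ one has $|G^{\epsilon,\Lambda}-\Gamma_0|\leq K$, for all $\Lambda\supset B$ and small $\epsilon$, with $K$ independent of $\Lambda$.

\emph{(iii)} Let $\mu\in\mcI$. For $N$ large and $\epsilon$ small the padded model satisfies $G(x,y)\leq K_N/|x-y|$. For $f_i\geq0$ supported in $\Lambda$, its moments $S^{\epsilon,N}$ satisfy
$$
S^{\epsilon,\Lambda}(f)\leq S^{\epsilon,N}(f)\leq S^{\epsilon,B}(f)+\eta(N),
$$
where $\eta(N)$ does not depend on $\epsilon$ and tends to $0$ as $N\to\infty$.
\end{prop}

\begin{prop}\label{PropUV}
For $\mu\in\mcI$ and $N$ large, $S^{\epsilon,N}(f)$ converges as $\epsilon\to0$. The limit is unchanged if the padded model and the $f_i$ are replaced by their images under an isometry of $\bbH$.
\end{prop}

\subsection{Proof of Theorem \ref{ThmBulk}}

The set $\mcI$ is non-empty by Proposition \ref{PropApriori}(i), and it contains $[\mu,\infty)$ as soon as it contains $\mu$. Let $\mu\in\mcI$.

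\step{Step 1 -- Convergence and invariance.} For $f_i\geq0$ the moments $S^{\epsilon,\Lambda}(f)$ increase with $\Lambda$, and they are bounded by \eqref{EqPhase} and the Gaussian bound. Set $\overline S=\sup_\Lambda\limsup_\epsilon S^{\epsilon,\Lambda}$ and $\underline S=\sup_\Lambda\liminf_\epsilon S^{\epsilon,\Lambda}$. Let $\gamma$ be an isometry. Apply the lower bound of Proposition \ref{PropApriori}(iii) to a padded model, and the upper bound to its image. By Proposition \ref{PropUV} the two middle terms have the same limit. Letting $N\to\infty$ gives
$$
\limsup_\epsilon S^{\epsilon,\Lambda}(f)\leq\liminf_\epsilon S^{\epsilon,\gamma B}(f\circ\gamma^{-1}).
$$
So $\overline S(f)\leq\underline S(f\circ\gamma^{-1})$ for all $\gamma$. Hence $\overline S=\underline S$ is invariant, and signed test functions follow by multilinearity. The Gaussian bound gives tightness in a local Sobolev space of negative order, and shows that the moments determine the limit $\bbP$. On a ball centred at $o$ the lattice model is reflection positive with respect to $\Pi=\{\xi^1=0\}$. So is $\bbP$, and invariance gives all the other planes. This proves (a).

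\step{Step 2 -- A spectral representation.} By \eqref{EqPhase} and invariance, the two-point function of $\bbP$ has a radial density $\sG$. By Proposition \ref{PropApriori}(ii) it is equivalent to $1/(4\pi r)$ as $r\to0$.

Let $f$ be a radial test function supported in a ball of radius $r_0$. The bounded continuous function $k=f*\sG*f$ satisfies $\sum c_ic_jk(r_i+r_j)\geq0$ for $r_i>r_0$, by reflection positivity. By the Bernstein--Widder theorem it is completely monotone on $(2r_0,\infty)$. Take $f=p(L_\bbH)f_0$ with $p$ a real polynomial, and let $f_0$ tend to a Dirac mass. We find that $p(L_\bbH)^2\sG$ is completely monotone on $(0,\infty)$. In particular
$$
\sG(r)=\int e^{-Er}m(dE)
$$
for a non-zero measure $m\geq0$. We \emph{define} $\Delta=\inf\operatorname{supp}m$, and \eqref{EqPhase} gives $\Delta>1$.

Let $\tau_a$ denote translation by $a$ and set $\widetilde m=m-\tau_2m$. Since $2\pi\sC_{E-1}=e^{-Er}/(1-e^{-2r})$, we have $\sG=2\pi\int\sC_{E-1}\,\widetilde m(dE)$. Away from the origin, $\sC_{E-1}$ is an eigenfunction of $L_\bbH$ with eigenvalue $e(E)=E(2-E)$. So $p(L_\bbH)^2\sG$ is the Laplace transform of
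$$
\sum_{n\geq0}\tau_{2n}\big((p\circ e)^2\,\widetilde m\big),
$$
and this measure is non-negative. On a bounded interval the sum is finite and $e$ is injective on $[1,\infty)$, so we may replace $p\circ e$ by any continuous function $q$. If $q$ is supported in an interval of length $1$, only the term $n=0$ charges that interval. Thus $\widetilde m\geq0$. The behaviour of $\sG$ at the origin shows that $2\pi\widetilde m$ has mass $1$. We conclude that
\begin{equation}\label{EqKL}
\sG\leq\sC_{\Delta-1},\qquad\textrm{and in particular}\qquad G(x,y)\leq\frac1{4\pi|x-y|}.
\end{equation}
Moreover $\sG$ is log-convex and $e^{\Delta r}\sG(r)$ decreases to $Z=m(\{\Delta\})$.

\step{Step 3 -- Back to the lattice.} We claim that for fixed $\Lambda$, and $x_\epsilon\to x$, $y_\epsilon\to y\neq x$,
\begin{equation}\label{EqPointwise}
\limsup_{\epsilon\to0}G^{\epsilon,\Lambda}(x_\epsilon,y_\epsilon)\leq G(x,y).
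\end{equation}
Raise $\sigma$ to $\sigma\vee T$ and let $M$ bound $-\sigma$ from above, with $M\geq0$. Lemma \ref{LemComparison} and Proposition \ref{PropFlat} give $G^{\epsilon,\Lambda}\leq k/T+kG^{\epsilon,\Lambda}$, where $k=(T+M)(\Gamma_T+K_ge^{-c\sqrt T|\cdot|})$. Using this bound in both variables,
$$
G^{\epsilon,\Lambda}\leq kG^{\epsilon,\Lambda}k+(k+k*k)/T.
$$
As $\epsilon\to0$ the kernel $k$ converges in $L^2$, and every weak $L^2$ limit point of $G^{\epsilon,\Lambda}$ is at most $G$. As $T\to\infty$ the limiting $k$ is an approximate identity. Since $G$ is continuous off the diagonal, \eqref{EqPointwise} follows.

We can therefore fix a sequence $(\epsilon_j,\Lambda_j)$, with $\Lambda_j=B(o,j)$, along which all moments converge, \eqref{EqPhase} holds, and $\sG^{\epsilon_j,\Lambda_j}\leq\sG+1/j$ at distances larger than $1/j$. Along this sequence $\sG^{\epsilon_j,\Lambda_j}\to\sG$ in $L^1_{\rm loc}$. It can be chosen to work for countably many masses at once. We use it, with dominated convergence, whenever we pass to the limit in a lattice inequality.

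\step{Step 4 -- The range of $\Delta$.} Let $\mu_1\in\mcI$ and $\nu_1=\Delta(\mu_1)-1$. Take $\nu>0$ and $\mu$ with $0<\mu_1-\mu<\nu_1^2-\nu^2$. The resolvent identity gives $\sC_{\nu_1}*\sC_\nu\leq\sC_\nu/(\nu_1^2-\nu^2)$. Fix $\Lambda$. Use \eqref{EqKL} and \eqref{EqPointwise} at distances larger than $r$. Use \eqref{EqPhase} at smaller distances, which contribute at most $Kr^2\sC_\nu$ to a convolution with $\sC_\nu$. For small $\epsilon$ we get, on $\Lambda\times\Lambda$,
$$
\sG^{\epsilon,\Lambda}_{\mu_1}\leq K\sC_\nu,\qquad(\mu_1-\mu)\,\sG^{\epsilon,\Lambda}_{\mu_1}*\sC_\nu\leq\alpha\,\sC_\nu,
$$
with $K$ and $\alpha<1$ independent of $\Lambda$. By Lemma \ref{LemComparison} the finite number $M=\sup\sG^{\epsilon,\Lambda}_\mu/\sC_\nu$ satisfies $M\leq K+\alpha M$. So $\mu\in\mcI$ and $\Delta(\mu)\geq1+\nu$.

It follows that $\mcI=(\mu_*,\infty)$ is open, that the non-decreasing function $(\Delta-1)^2$ is $1$-Lipschitz, and that $(\Delta-1)^2\leq\mu-\mu_*$. Also $\Delta\to\infty$ as $\mu\to\infty$, by Proposition \ref{PropApriori}(i). To prove (c) it remains to see that $\mu_*>-\infty$.

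Take a ball $\Lambda$ around $o$ so small that $3g(v)\int_\Lambda z_u^{-2}(4\pi|u-v|)^{-2}du\leq\frac14z_v^{-2}$ on $\Lambda$. Fix $\mu_1\in\mcI$, and let $\mu<\mu_1$ belong to $\mcI$. By \eqref{EqKL} and \eqref{EqPointwise}, for small $\epsilon$ we have $3g(v)\int z_u^{-2}G(u,v)^2du\leq\frac12z_v^{-2}$ at mass $\mu$, hence at all larger masses. On $[\mu,\mu_1]$ the first inequality in \eqref{EqSkeleton} then gives
$$
-\partial_\mu G(x,y)=\int z_u^{-2}\Big\{G(x,u)G(u,y)+\tfrac12U(x,y,u,u)\Big\}du\geq\frac12\int z_u^{-2}G(x,u)G(u,y)\,du.
$$
By Cauchy--Schwarz, $s=\iint G$ satisfies $-s'\geq cs^2$, with $c$ depending only on $\Lambda$. So $c(\mu_1-\mu)\leq1/s(\mu_1)$. By Proposition \ref{PropApriori}(ii), $s(\mu_1)$ is bounded below as $\epsilon\to0$. Hence $\mcI$ is bounded below.

\step{Step 5 -- The amplitude $Z$ is positive.} Let $H_\pm$ be the two sides of $\Pi$, and let $\sG_T$ be the two-point function at mass $\mu+T$. For $x\in H_-$ and $y\in H_+$ set
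$$
J_R(x,y)=\int_{H_-\setminus B(o,R)}\int_{H_+}\big(\delta_x+T\sG(x,\cdot)dV\big)(du)\;\sG_T(u,v)\;\big(\delta_y+T\sG(y,\cdot)dV\big)(dv).
$$
On the lattice, mark a path from $x$ to $y$ at the rings of a Poisson clock of rate $T/z^2$, and list its starting point, its marks and its endpoint. Let $v$ be the first entry in $H_+$ and let $u$ be the previous one. Cut the path at $u$ and $v$ and sum over the three pieces, the last one first. The middle piece carries no mark, so it contributes at most $\sG_T$, as in Lemma \ref{LemComparison}. We obtain the following fact, which remains true in the presence of any additional non-negative potential:
\begin{equation}\label{EqMarks}
\textit{for $x\notin B(o,R)$, the paths with no mark in $B(o,R)$ have total weight at most $J_R(x,y)$.}
\end{equation}
Let $\mcC_\pm\subset H_\pm$ be the set of points at distance at least $2$ from $\Pi$ whose projection on $\Pi$ lies in $B(o,1)$.

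\begin{lem}\label{LemCrossing}
For $T$ large there is $K$ such that, in the continuum, for all $R\geq0$, $x\in\mcC_-$ and $y\in\mcC_+$,
$$
J_R(x,y)\leq K\big(e^{-(2\Delta-2)R}+e^{-d(o,x)}+e^{-d(o,y)}\big)\,\sG(x,o)\,\sG(o,y).
$$
\end{lem}

\begin{proof}
By log-convexity there is $A\geq\Delta$ such that $-A\leq(\log\sG)'\leq-\Delta$ on $[1,\infty)$. Choose $T$ with $\sG_T\leq\sC_{3A+3}$. Given $u\in H_-$ and $v\in H_+$, let $p$ be the point where the segment $[u,v]$ meets $\Pi$. The hyperbolic Pythagoras theorem gives $d(x,p)\geq d(x,o)+d(o,p)-4$. Therefore
$$
\sG(x,u)\leq K\Big(1+\frac1{d(x,u)}\Big)e^{Ad(u,p)}\,\sG(x,p),\qquad\sG(x,p)\leq Ke^{-\Delta d(o,p)}\,\sG(x,o),
$$
and similarly for $y$ and $v$. Since $d(o,p)\geq d(o,u)-d(u,v)$, the integrand of the term without Dirac masses is at most $K\sG(x,o)\sG(o,y)$ times
$$
\Big(1+\frac1{d(x,u)}\Big)\Big(1+\frac1{d(y,v)}\Big)e^{-2\Delta d(o,u)}\,e^{3Ad(u,v)}\,\sG_T(u,v).
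$$
The integral over $v$ is bounded. As spheres have area of order $e^{2r}$ and $\Delta>1$, the integral over $u\notin B(o,R)$ gives $Ke^{-(2\Delta-2)R}$.

In the term with $u=x$ we have $d(x,v)\geq d(x,o)-1$. The same bound on $\sG(v,y)$ shows that this term is at most $Ke^{-(A+1)d(x,o)}\sG(o,y)$, which suffices since $\sG(x,o)\geq ce^{-Ad(x,o)}$. The term with $v=y$ is symmetric, and the last term $\sG_T(x,y)$ obeys the same bound.
\end{proof}

Take $R=0$, and $x,y$ at distance $r\geq2$ from $o$ on the geodesic orthogonal to $\Pi$. Then \eqref{EqMarks} and the lemma give $\sG(2r)\leq K\sG(r)^2$. So $a(r)=Ke^{\Delta r}\sG(r)$ satisfies $a(2r)\leq a(r)^2$. If $a(r)<1$ for some $r\geq2$, then $a$ decays exponentially along the sequence $2^kr$, which contradicts the definition of $\Delta$. Hence $Z\geq1/K$. This proves (b) and completes the proof of Theorem \ref{ThmBulk}. \hfill$\square$

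\section{The boundary theory}\label{SecBoundary}

This section proves Theorem \ref{ThmBoundary}.

\subsection{Existence of the limit}

Place $X=(0,s)$ and $Y=o$, and let $s\to0$. For $u$ and $v$ in the unit ball one has $e^{d(su,v)}\sim|v|^2/(s\,z_uz_v)$ uniformly. As $\rho$ is invariant under the inversion in the unit sphere, Theorem \ref{ThmBulk}(b) gives
$$
\bbE[\phi_X\phi_Y]\sim Z\zeta^2e^{-\Delta d(X,Y)}\qquad\textrm{as }d(X,Y)\to\infty.
$$
If $X\to\xi$ and $Y\to\eta\neq\xi$, then $z_Xz_Ye^{d(X,Y)}\to|\xi-\eta|^2$. So $\bbE[\mcO_X\mcO_Y]\to|\xi-\eta|^{-2\Delta}$. The same holds if the two fields are built from different densities $\rho$.

Take a small circle enclosing $\xi_1$ and none of the other points, with centre different from $\xi_1$. Let $\Theta$ be the reflection in the plane that it bounds. We have $\Theta\mcO_X=(z_{\Theta X}/z_X)^\Delta\mcO_{\Theta X}$, and this factor is continuous up to the boundary. With $F=\mcO_{X_2}\cdots\mcO_{X_n}$, reflection positivity gives
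$$
\big|\bbE[(\mcO_X-\mcO_{X'})F]\big|^2\leq\bbE\big[(\mcO_X-\mcO_{X'})\,\Theta(\mcO_X-\mcO_{X'})\big]\;\bbE[F\,\Theta F].
$$
As $X,X'\to\xi_1$, the four two-point functions in the first factor have the same limit, so this factor tends to $0$. The second factor stays bounded, by the Gaussian bound. Moving one point at a time, we see that $\bbE[\mcO_{X_1}\cdots\mcO_{X_n}]$ is Cauchy. Taking different densities for $X$ and $X'$ shows that the limit does not depend on $\rho$.

The limit holds for an arbitrary approach to the boundary, so $\mcS_n$ is continuous. M\"obius maps extend to isometries of $\bbH$ with $z_{\gamma X}/z_X\to|\gamma'(\xi)|$, which gives the covariance. Symmetry, reflection positivity and the Gaussian bound pass to the limit.

For clustering, split the points into two groups $A$ and $A'$. In \eqref{EqPairings}, the pairings that do not join the groups contribute at most $\langle\psi_A\rangle\langle\psi_{A'}\rangle$. With Griffiths' inequality, $\mcS(A\cup A')-\mcS(A)\mcS(A')$ thus lies between $0$ and the sum of the Wick products that join the groups. This sum tends to $0$ when $A'$ is translated to infinity.

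\subsection{The limit is not Gaussian}

By \eqref{EqAizenman} it suffices to show that Wick's formula fails for some $\mcS_{2n}$. We assume that it holds and derive a contradiction for large $n$. The constants below do not depend on $n$ or on the chosen points.

\step{Step 1 -- Sampling $n$ paths.} We know that $\sG(r)\asymp e^{-\Delta r}$ for $r\geq1$. So Lemma \ref{LemCrossing} provides $R$ such that $J_R\leq\sG/8$ for $x\in\mcC_-$ and $y\in\mcC_+$ far enough from $o$. Set $B=B(o,R)$ and $B'=B(o,R+1)$. Fix $r_0>0$ such that the Euclidean $r_0$-neighbourhood of $B'$ lies in $B(o,R+2)$.

Pick $n$ distinct boundary points near $(-1,0)$ and $n$ near $(1,0)$. Take $X_k\in\mcC_-$ and $Y_k\in\mcC_+$ very close to them. Define test functions $\rho_k,\rho_k'$ by $\psi(\rho_k)=\phi_{X_k}/\sG(X_k,o)$ and $\psi(\rho'_k)=\phi_{Y_k}/\sG(Y_k,o)$. On a lattice far enough in the sequence $(\epsilon_j,\Lambda_j)$ the following holds.
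\begin{itemize}
\item[(a)] One has $G(\rho_k,\rho_k')\geq c$, and the bound \eqref{EqMarks}, integrated against $\rho_k$ and $\rho_k'$, is at most $\frac14G(\rho_k,\rho'_k)$.
\item[(b)] The functions $G(\rho_k,\cdot)$ and $G(\rho'_k,\cdot)$ are at most $K$ on $B(o,R+2)$. For $v\in B'$,
$$
\int_{|v'-v|>r_0}g(v')\,G(v,v')^3\,G(\rho_k,v')\,dv'\leq K.
$$
\item[(c)] The term of \eqref{EqPairings} that pairs each $\rho_k$ with $\rho_k'$ is at least $\frac34\prod_kG(\rho_k,\rho_k')$.
\end{itemize}
For (b) we use that, in the continuum, $\sG(\rho_k,v')\leq Ke^{\Delta d(o,v')}$ and $\sG(r)^3e^{\Delta r}$ is integrable at infinity. Property (c) follows from Wick's formula at the boundary, since no pairing exceeds its Gaussian value.

Sample paths one after the other. Given $\omega_1,\dots,\omega_{k-1}$, the path $\omega_k$ has the sub-probability law
$$
w_{\omega_1\cdots\omega_{k-1}}(\omega)\,P_{\rho_k\rho'_k}(d\omega)\big/G(\rho_k,\rho'_k).
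$$
With the missing probability the procedure stops, and this path and all later ones are empty. Write $\mathbf E$ for the expectation, $\ell_k$ for the local time of $\omega_k$, and $\bar\ell_k$ for its conditional mean given the previous paths. By (c) the procedure succeeds with probability at least $3/4$. By (a), each $\omega_k$ then has a mark in $B$ with probability at least $1/2$. Hence
\begin{equation}\label{EqTimeInB}
\mathbf E\int_B\bar\ell_k\geq c.
\end{equation}

Fix $f\in C_c^\infty(B',[0,1])$ equal to $1$ on $B$, and set
$$
W_k=2gf\sum_{j<k}\ell_j,\qquad\overline W_k=2gf\sum_{j<k}\bar\ell_j,\qquad u_k=G_{W_k}(\rho_k,\cdot),
$$
where $G_W$ refers to the model with potential $\sigma+W$. By \eqref{EqLocalTime}, on $B'$,
\begin{equation}\label{EqMoments}
\bar\ell_k\leq Ku_k\leq K,\qquad\mathbf E[\ell_k(v)\ell_k(v')]\leq KG(v,v').
\end{equation}

\step{Step 2 -- An energy estimate.} Write $W=W_k$ and $u=u_k$. Integration by parts in the model with potential $\sigma+W$, and the first inequality in \eqref{EqSkeleton}, give for $v\in B'$
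$$
\Big(L_\epsilon+\sigma+W+3g\big(G_W(v,v)-\Gamma_0(0)\big)+6g^2b\Big)u(v)\leq6g(v)\int g(v')G(v,v')^3u(v')\,dv'.
$$
By Proposition \ref{PropApriori}(ii) we have $|G-\Gamma_0|\leq K$ on $B(o,R+2)$. Also $b=\int_{|h|\leq r_0}\Gamma_0^3+O(1)$. Set $\mathsf d(v)=G(v,v)-G_W(v,v)$ and $a=gu$. With (b) we obtain
$$
(L_\epsilon+W)u(v)\leq K+K\mathsf d(v)+6g(v)\int_{|h|\leq r_0}\Gamma_0(h)^3\big(a(v+h)-a(v)\big)dh.
$$
Multiply by $f^2u$ and integrate. In the last term use $2a(v)(a(v+h)-a(v))\leq a(v+h)^2-a(v)^2$, and transfer the difference to the Lipschitz function $f^2$. This bounds that term by $K$. Since $\int f^2uL_\epsilon u\geq\|\nabla(fu)\|_2^2-K$, we get
\begin{equation}\label{EqEnergy}
\|\nabla(fu)\|_2^2+\int W(fu)^2\leq K+K\int_{B'}\mathsf d.
\end{equation}

Let $G_{T'}$ be the two-point function at mass $\mu+T'$. We have $G_W\geq G_{T',W}$, so two applications of Lemma \ref{LemComparison} give
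$$
\mathsf d(v)\leq T'(G_{T'}z^{-2}G)(v,v)+\int W(v')\,G_{T'}(v,v')^2dv'.
$$
The first term is bounded by a constant depending on $T'$. By \eqref{EqMoments} we have $\mathbf EW\leq Kn$. So by Proposition \ref{PropApriori}(i) the mean of the second term is at most $n$ times a quantity that vanishes as $T'\to\infty$. Choosing $T'$ as a function of $n$, we see that the mean of \eqref{EqEnergy} is $o(n)$, uniformly in $k\leq n$.

\step{Step 3 -- Conclusion.} The difference $W_k-\overline W_k$ is a sum of martingale increments. For the Hilbert norm $\|h\|_{-1}^2=\iint h\,\Gamma_0h$, the bound \eqref{EqMoments} gives $\mathbf E\|W_k-\overline W_k\|_{-1}^2\leq Kn$. As $fu_k$ is bounded,
$$
\mathbf E\Big|\int(W_k-\overline W_k)(fu_k)^2\Big|\leq K\,\mathbf E\big[\|W_k-\overline W_k\|_{-1}\|\nabla(fu_k)\|_2\big]=o(n).
$$
So $\mathbf E\int_B\overline W_ku_k^2=o(n)$. Since $\overline W_k\leq Kn$, Cauchy--Schwarz gives $\mathbf E\int_B\overline W_ku_k=o(n)$. We have $g\geq c$ on $B$; this is where $\lambda>0$ is used. With \eqref{EqMoments} it follows that
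$$
\mathbf E\int_B\Big(\sum_{k\leq n}\bar\ell_k\Big)^2\leq Kn+K\sum_{k\leq n}\mathbf E\int_B\overline W_ku_k=o(n^2).
$$
By \eqref{EqTimeInB} the left-hand side is at least $cn^2$. This contradiction completes the proof of Theorem \ref{ThmBoundary}. \hfill$\square$

\section{Uniqueness and symmetry breaking}\label{SecPhases}

\begin{lem}\label{LemField}
For a test function $h\geq0$, the mean $m_h$ of $\phi$ under $\bbP^h$ satisfies
$$
\sG h-\lambda\,\sG\big((\sG h)^3\big)\leq m_h\leq\sG h,
$$
and the covariance kernel of $\bbP^h$ lies between $0$ and $\sG$.
\end{lem}

\begin{proof}
It suffices to work on the lattice, in the variable $\psi$. The bounds on the covariance are the FKG and GHS inequalities, and they give $m_h\leq Gh$. By \eqref{EqRW},
$$
m_h(x)=\int P_{xh}(d\omega)\,w(\omega)\,\frac{\langle e^{\psi(h)}\rangle_\omega}{\langle e^{\psi(h)}\rangle}.
$$
Switch on the potential $2sg\ell_\omega$ for $0\leq s\leq1$. The derivative in $s$ of the logarithm of the ratio is $-\int g\ell\,(\langle\psi^2\rangle_{s,h}-\langle\psi^2\rangle_{s,0})$. By GHS it is at least $-\int g\ell\,(Gh)^2$. So the ratio is at least $1-\int g\ell\,(Gh)^2$, and \eqref{EqLocalTime} gives the lower bound.
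\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPhases}]
Let $\Delta>2$. By FKG, the lattice measures with fields $h$ and $0$ are both stochastically dominated by the one with field $|h|$. Gluing the two monotone couplings gives a coupling in which the two values of $\phi(f)$ differ in mean by at most $3\,\sG(|f|,|h|)$, for every $f$. Since $\sG$ is integrable, this tends to $0$ along any admissible sequence $h_j$. So $\bbP^{h_j}\to\bbP$.

Let now $\nu=\Delta-1<1$. Let $k_j$ be a multiple of a fixed bump function of $d(o,\cdot)-j$, normalized by $\sG(\rho,k_j)=1$. Then $\|k_j\|_\infty\asymp e^{(\Delta-2)j}\to0$. Set $\varphi(r)=\sinh(\nu r)/(\nu\sinh r)$. The mean of $\sC_\nu(u,\cdot)$ over the sphere of radius $R$ about $o$ is $\varphi(r\wedge R)\,\sC_\nu(r\vee R)$, where $r=d(o,u)$. It is at most $\varphi(r)\sC_\nu(R)$. By Theorem \ref{ThmBulk}(b),
$$
\sG k_j(u)\leq K\varphi(r)\leq Ke^{-(2-\Delta)r}.
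$$
As $\int^\infty e^{-\Delta r}e^{-3(2-\Delta)r}e^{2r}dr<\infty$, Lemma \ref{LemField} shows that the mean of $\phi_o$ under $\bbP^{tk_j}$ lies in $[t-Kt^3,t]$, for all $j$ and $t\geq0$. This mean is continuous in $t$. So for small $m\geq0$ it equals $m$ at some $t_j\leq2m$. The lemma also bounds the second moments of $\bbP^{t_jk_j}$ locally uniformly. Hence these measures are tight, and $\phi_o$ has mean $m$ under any limit point. Negative values of $m$ follow by symmetry.
\end{proof}

\section{A priori estimates}\label{SecApriori}

The facts on lattice Green functions used from now on are collected in Appendix \ref{SecAppendix}.

\subsection{Proof of Proposition \ref{PropFlat}}

The model is a perturbation, on finitely many sites, of the Gaussian measure with covariance $\Gamma_T$. It is a limit of models on boxes, so the inequalities of Section \ref{SecBulk} apply. Rescale space by $\sqrt T$. We get a model of mesh at most $1$ and reference covariance $\Gamma=\Gamma_1$, in which the coefficient of $\psi^2/2$ is
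$$
1+v-3g\Gamma(0)+6g^2\beta,\qquad\beta=\int\Gamma^3.
$$
By \eqref{EqGreen0} and \eqref{EqGreenT}, the new $g$ and $v$ satisfy $|g|,|\nabla g|,|v|\leq\delta=K_gT^{-1/2}$.

Let $2a$ be the decay rate in \eqref{EqGreenT}. Set $E=G-\Gamma$ and $\|E\|=\sup e^{a|x-y|}|E(x,y)|$. We claim that $\|E\|\leq1$ implies $\|E\|\leq K\delta$. Integration by parts gives
$$
E(x,y)=-\int\Gamma(x-u)\Big\{\big(v+3gE(u,u)+6g^2\beta\big)G(u,y)+g(u)U(u,u,u,y)\Big\}du.
$$
By \eqref{EqSkeleton}, $U(u,u,u,y)=-6\int g(u')G(u,u')^3G(u',y)du'$ up to an error at most
$$
54\delta^2\iint G(u,u'')^2\,G(u'',u')^2\,G(u,u')\,G(u',y)\,du''du'.
$$
If $\|E\|\leq1$, both $|G^3-\Gamma^3|(u,u')$ and the kernel multiplying $G(u',y)$ in this error are at most $K(1+|u-u'|^{-2})e^{-2a|u-u'|}$. The two remaining divergent terms combine into
$$
6\int g(u')G(u',y)\int\Gamma(h)^3\big(F(u'+h)-F(u')\big)dh\,du',\qquad F=g\,\Gamma(x-\cdot).
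$$
By \eqref{EqGreenT}, the $L^2$ norm of $e^{3a|x-\cdot|/2}(F(\cdot+h)-F)$ is at most $K\delta|h|^{1/2}e^{2a|h|}$, which is integrable against $\Gamma(h)^3$. With Young's inequality for the other terms we get
$$
|E(x,y)|\leq\int k(x,u')G(u',y)\,du',\qquad\big\|e^{3a|x-\cdot|/2}k(x,\cdot)\big\|_2\leq K\delta.
$$
Since $\|e^{-3a|x-\cdot|/2}G(\cdot,y)\|_2\leq Ke^{-a|x-y|}$, the claim follows.

Replace $(g,v)$ by $(sg,sv)$, with $0\leq s\leq1$. Two integrations by parts give $E=\Gamma M_s\Gamma$, where $M_s$ is a finite matrix depending continuously on $s$. So $\|E\|$ is continuous in $s$, and it vanishes at $s=0$. If $K\delta<1$ it never reaches $1$, and $\|E\|\leq K\delta$ at $s=1$. Scaling back gives the first bound of the proposition. The second one follows, after increasing $K_g$ and decreasing $c$. \hfill$\square$

\subsection{Screening}

For a ball $B$ let $B_r$ be the set of its points at Euclidean distance more than $r$ from $\partial B$, and let $B^+$ be $B$ together with its lattice neighbours.

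\begin{lem}\label{LemScreening}
Fix $B$, $r$, $M$ and $0\leq g\in C_c^\infty(\bbH)$. Consider a model whose coupling agrees with $g$ on $B$, with $\sigma\geq-M$ on $B$ and $\sigma\geq N$ on $B\setminus B_{3r}$. Let $G_B$ refer to its restriction to $B$. If $N$ is large and $\epsilon$ is small, there is a primed model on $B$, as in Lemma \ref{LemComparison}, such that for $x\in B_{3r}$ and all $y$
$$
G(x,y)-G_B(x,y)\leq(G'\mcW G)(x,y)\leq Ke^{-cN^{1/4}}\big(1+\|G_B(x,\cdot)\|_{L^1}\big)\|G(\cdot,y)\|_{L^1(B^+)}.
$$
The constants depend only on $B,r,M$ and $g$.
\end{lem}

\begin{proof}
Set $\delta(u)=\operatorname{dist}(u,\partial B)+\epsilon^{1/2}$ and $W=\delta^{-4}\mathbf 1_{B\setminus B_r}$. The first inequality is Lemma \ref{LemComparison}, as $G'\leq G_B$. For the second one fix $u\in B\setminus B_r$ and set $T=N\vee(3\delta(u)/2)^{-4}\leq\epsilon^{-2}$. For $N$ large, $\sigma+W\geq T$ at all the points of $B$ within distance $\delta(u)/2$ of $u$.

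Raise the potential of the primed model to $(\sigma+W)\vee T$. The added potential is at most $T+M$, and it vanishes within distance $\delta(u)/2$ of $u$. We also have $|u-x|\geq\delta(u)\geq\frac23T^{-1/4}$. So Lemma \ref{LemComparison} and Proposition \ref{PropFlat} give
$$
G'(u,x)\leq KT^{5/4}e^{-cT^{1/4}}\big(1+\|G_B(x,\cdot)\|_{L^1}\big).
$$
The coefficients of $\mcW$ at $u$ are at most $K\delta(u)^{-4}\leq KT$, because $\delta(u)\leq2\epsilon^{1/2}$ next to $\partial B$. The result follows since $T\geq N$.
\end{proof}

\subsection{Proof of Proposition \ref{PropApriori}}

(i) A horizontal translation and a dilation send any lattice point $x$ to $o$. They send the hyperbolic model to the hyperbolic model of mesh $\epsilon/z_x$. Apply Lemma \ref{LemScreening} to the Euclidean ball of centre $o$ and radius $1/2$, with $r=1/8$ and $N=4\mu/9$, and bound $G_B$ by Proposition \ref{PropFlat}. With $d=d(x,y)$ this gives
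$$
\sG(x,y)\leq Kd^{-1}e^{-c\sqrt\mu\,d}\,\mathbf 1_{d\leq1}+\eta\int_{d(x,v)\leq1}\sG(v,y)\,dV(v),
$$
where $\eta\to0$ as $\mu\to\infty$, and $K,c,\eta$ do not depend on $\Lambda$. Given $a$, the finite number $M=\sup_{x,y}e^{ad(x,y)}\int_{d(x,v)\leq1}\sG(v,y)dV(v)$ thus satisfies $M\leq K_a+K_a\eta M$. For large $\mu$ we get
$$
\sG(x,y)\leq Kd^{-1}e^{-c\sqrt\mu\,d}\,\mathbf 1_{d\leq1}+2K_a\eta\,e^{-ad},
$$
which implies both claims.

(ii) Choose $r$ such that the compact set lies in $B_{3r}\times B_{3r}$, and take $\mu_1$ large. By Lemma \ref{LemComparison} and \eqref{EqPhase} we have $G_\mu\leq G_{\mu_1}+K$. By Lemma \ref{LemScreening} and Proposition \ref{PropFlat} we have $G_{\mu_1}\leq G_{\mu_1,B}+K\leq\Gamma_0+K$. For the lower bound take $T\geq\sup_B\sigma$ large, and apply Lemma \ref{LemScreening} to $G^T$. This gives $G_\mu\geq G^T_B\geq G^T-K\geq\Gamma_0-K$.

(iii) The lower bound on the moments is Griffiths' inequality. Choose $r$ with $\{\theta<1\}\subset B_{3r}$. Outside $B_{3r}$ the padded model has $\sigma\geq T=cN$. Its restriction to $B$ is dominated by the hyperbolic model on $B$, which satisfies \eqref{EqPhase}. So Lemma \ref{LemScreening} gives, with $\eta=e^{-cN^{1/4}}$,
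\begin{equation}\label{EqInside}
G(x,y)\leq\frac K{|x-y|}+K\eta\,\|G(\cdot,y)\|_{L^1(D)}\qquad(x\in B_{3r}).
\end{equation}
Raising $\sigma$ to $\sigma\vee T$ gives, on the whole of $D$,
\begin{equation}\label{EqOutside}
G\leq G^T+2T\,G^T\mathbf 1_{B_{3r}}G.
\end{equation}
Integrate \eqref{EqOutside} and then \eqref{EqInside} in $x$. Since $T\|G^T(\cdot,u)\|_{L^1}\leq K$, we find $\|G(\cdot,y)\|_{L^1(D)}\leq K+K\eta\|G(\cdot,y)\|_{L^1(D)}$. For large $N$ this norm is therefore bounded independently of $N$ and $y$. Now \eqref{EqInside} and \eqref{EqOutside} give $G\leq K_N/|x-y|$. For $x\in\Lambda$ we also have $(G'\mcW G)(x,y)\leq K\eta$, so the upper bound on the moments follows from the second part of Lemma \ref{LemComparison}. \hfill$\square$

\section{Restoring the isometries}\label{SecUV}

We prove Proposition \ref{PropUV} by approximating the padded model, uniformly in $\epsilon$, by an explicit measure whose continuum limit is intrinsic. Constants may depend on the padded model. By the Gaussian bound it suffices to treat the expectations $\langle\Phi(\phi(f_1),\dots,\phi(f_n))\rangle$ for bounded Lipschitz functions $\Phi$.

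\step{Step 1 -- A decomposition into scales.} Set $t_0=1/(\mu+N)$ and $v=N(\theta-1)/z^2$. Let $\mcK\subset D$ be a closed ball whose interior contains the supports of $g$, $v$ and the $f_i$. With Dirichlet conditions on $D$, set
$$
Q_t=\big(L_\epsilon+t^{-1}z^{-2}\big)^{-1},\qquad Q_0=0,\qquad\dot Q_t=t^{-2}Q_tz^{-2}Q_t,\qquad r_t=\sqrt t\vee\epsilon.
$$
Under a probability $\mathbf P$, let $(\psi_t)_{0\leq t\leq t_0}$ be the Gaussian process with independent increments such that $\psi_{t_0}=0$ and $\psi_s-\psi_t$ has covariance $Q_t-Q_s$ for $s<t$. The padded model is the law of $\psi_0$ under $\mathbf Q\propto e^{-V_0(\psi_0)}\mathbf P$, where
$$
V_0(\psi)=\int\tfrac g4\psi^4+\tfrac12\big(v-3g\Gamma_0(0)+6g^2b\big)\psi^2.
$$
Extend lattice fields by multilinear interpolation and define
$$
\|\psi\|_t=r_t^{1/2}\Big(\sup_\mcK|\psi|+r_t^{1/4}[\psi]_{C^{1/4}(\mcK)}\Big).
$$
This norm increases with $t$. Lemma \ref{LemGreen} gives
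\begin{equation}\label{EqSmoothing}
\|\dot Q_tF\|_t\leq Kr_t^{1/2}\|F\|_\infty .
\end{equation}

We claim that, for all $p$ and $\eta>0$,
\begin{equation}\label{EqSmallField}
\bbE\|Y\|_t^p\leq K_{p,\eta}\,r_t^{-\eta}
\end{equation}
when $Y$ is a centred Gaussian field with covariance at most $Q_{t_0}-Q_t$, and also when $Y=\psi_t$ under $\mathbf Q$. In the Gaussian case, integrating $\dot Q_s$ over $[t,t_0]$ bounds the variance of $Y(x)$ by $K/r_t$, and that of $Y(x)-Y(x')$ by $K|x-x'|/r_t^2$. Kolmogorov's criterion on cubes of side $r_t$, with moments of high order to sum over the cubes, gives \eqref{EqSmallField}.

The conditional law of $\psi_t$ given $\psi_0$ is the same under $\mathbf P$ and $\mathbf Q$. So under $\mathbf Q$
$$
\psi_t(x)=\psi_0(k_x)+Y(x),\qquad k_x=(t^{-1}-t_0^{-1})\,z^{-2}Q_t(\cdot,x),
$$
where $Y$ is an independent Gaussian field whose covariance is at most $Q_t$ and at most $Q_{t_0}-Q_t$. The Gaussian bound, the estimate $G\leq K/|x-y|$ and the Hardy--Littlewood--Sobolev inequality give $\|\psi_0(k)\|_{L^p(\mathbf Q)}\leq K_p\|k\|_{6/5}$ for every $k$. By Lemma \ref{LemGreen} we have $\|k_x\|_{6/5}\leq Kr_t^{-1/2}$ and $\|\nabla_xk_x\|_{6/5}\leq Kr_t^{-3/2}$. Kolmogorov's criterion again gives \eqref{EqSmallField}.

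For a smooth $f$ supported in $\mcK$ one has $t^{-1}z^{-2}Q_tf=f-z^{-2}Q_tL_\epsilon(z^2f)$. The same decomposition thus shows that
\begin{equation}\label{EqTestFunctions}
\|\psi_t(f)-\psi_0(f)\|_{L^2(\mathbf Q)}\leq K\sqrt t.
\end{equation}

\step{Step 2 -- An approximate effective potential.} Give $g$ the order $1$ and $v$ the order $2$. We solve Polchinski's equation up to order $3$, modulo constants. That is, with $F^k=\nabla V^k$,
\begin{equation}\label{EqPolchinski}
\partial_tV^k_t=\tfrac12\operatorname{tr}\big(\dot Q_t\nabla^2V^k_t\big)-\tfrac12\sum_{i+j=k}\big(F^i_t,\dot Q_tF^j_t\big)\qquad(1\leq k\leq3),
\end{equation}
where $V^k_0$ is the part of order $k$ of $V_0$. Let $H_j$ be the $j$-th Hermite polynomial of $\psi(x)$ with variance $c_t(x)=\Gamma_0(0)-Q_t(x,x)$. The first two cumulants of $V_0$ give, with pointwise powers of the kernel $Q_t$,
\begin{align*}
V^1_t&=\tfrac14\int gH_4,\\
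V^2_t&=\tfrac12\int v\psi^2-\tfrac12\big(gH_3,Q_t\,gH_3\big)-\tfrac94\big(gH_2,Q_t^2\,gH_2\big)+3\Big\{\int b\,g^2\psi^2-\big(g\psi,Q_t^3\,g\psi\big)\Big\}.
\end{align*}
With $\zeta_{s,t}$ a Gaussian field of covariance $Q_t-Q_s$ and $R_s=(F^1_s,\dot Q_sF^2_s)$, Duhamel's formula gives
\begin{equation}\label{EqV3}
V^3_t(\psi)=-\int_0^t\bbE\big[R_s(\psi+\zeta_{s,t})-R_s(\zeta_{s,t})\big]ds.
\end{equation}
We claim that for every small $\eta>0$
\begin{equation}\label{EqForces}
\|F^k_t(\psi)\|_\infty\leq K\,r_t^{k-5/2-\eta}\big(1+\|\psi\|_t\big)^{2k+1}\qquad(1\leq k\leq3).
\end{equation}
By Lemma \ref{LemGreen} we have $|c_t|\leq K/r_t$ on $\mcK$, and $\int Q_t(x,y)^jdy\leq Kr_t^{3-j}$ for $j=1,2$. This covers $F^1$ and all of $F^2$ except the gradient of the braces. That gradient is
$$
2g(x)\Big\{\Big(b(x)-\int Q_t(x,y)^3dy\Big)(g\psi)(x)+\int Q_t(x,y)^3\big((g\psi)(x)-(g\psi)(y)\big)dy\Big\}.
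$$
The first coefficient is $O(1+|\log r_t|)$, by \eqref{EqGreen0} and Lemma \ref{LemGreen}. The last integral is at most $Kr_t^{-1/2}\|\psi\|_t$, thanks to the H\"older norm. So \eqref{EqForces} holds for $k=1,2$. The same estimates bound the derivatives $DF^k_t[h]$, with one factor $1+\|\psi\|_t$ replaced by $\|h\|_t$. By \eqref{EqSmoothing},
$$
\|\nabla R_s\|_\infty=\big\|DF^1_s[\dot Q_sF^2_s]+DF_s^2[\dot Q_sF_s^1]\big\|_\infty\leq Kr_s^{-3/2-\eta}\big(1+\|\psi\|_s\big)^7.
$$
Inserting this bound and \eqref{EqSmallField} in \eqref{EqV3} gives the case $k=3$.

Set $\widetilde V=V^1+V^2+V^3$ and $F=\nabla\widetilde V$. The error in Polchinski's equation is $\mathcal E_s=\frac12\sum_{i+j\geq4}(F^i_s,\dot Q_sF^j_s)$. With $\mcN_s=1+\|\psi_s\|_s$ we obtain, for $s\leq1$,
\begin{equation}\label{EqError}
|\mathcal E_s(\psi_s)|+\|\dot Q_sF_s(\psi_s)\|_s\leq Ks^{-3/4}\mcN_s^{14}.
\end{equation}

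\step{Step 3 -- A change of measure.} Fix a small $t$ and run the time backwards from $t$ to $0$. It\^o's formula and \eqref{EqPolchinski} give
\begin{equation}\label{EqIto}
e^{-V_0(\psi_0)}=\textrm{const}\cdot e^{-\widetilde V_t(\psi_t)}\,\mathcal M\,\exp\Big(\int_0^t\mathcal E_s\,ds\Big),
\end{equation}
where the constant is deterministic and $\mathcal M$ is the stochastic exponential of $-\int F_s\cdot d\psi_s$. Stop at the first time $s$ at which $\int_s^tu^{-3/4}\mcN_u^{14}du$ reaches $t^{1/8}$. Let $\mathcal A$ be the event that this never happens. By \eqref{EqSmallField} and Markov's inequality, $\mathbf Q(\mathcal A^c)\leq Kt^{1/16}$. On $\mathcal A$ the last factor in \eqref{EqIto} is $1+O(t^{1/8})$, by \eqref{EqError}.

For fixed $\epsilon$ the stopped exponential $\mathcal M$ satisfies Novikov's condition. Given $\psi_t$, it defines a probability $\widetilde{\mathbf Q}$ under which, until the stopping time,
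$$
\psi_s=\psi_t+Y_s-\int_s^t\dot Q_uF_u(\psi_u)\,du,
$$
with $Y_s$ Gaussian of covariance $Q_t-Q_s$. By \eqref{EqError} the drift has norm $\|\cdot\|_s$ at most $Kt^{1/8}\leq1$. So $\mcN_s\leq2+\|\psi_t\|_t+\|Y_s\|_s$ until the stopping time. If $\|\psi_t\|_t\leq t^{-1/250}$, then \eqref{EqSmallField} and Markov's inequality give $\widetilde{\mathbf Q}(\mathcal A^c)\leq Kt^{1/16}$. Uniformly for such $\psi_t$, we have proved that
$$
\bbE_{\mathbf P}\big[e^{-V_0(\psi_0)}\mathbf 1_{\mathcal A}\,\big|\,\psi_t\big]=\textrm{const}\cdot e^{-\widetilde V_t(\psi_t)}\big(1+O(t^{1/16})\big).
$$

Call \emph{cut-off} a continuous function $\vartheta:C^{1/4}(\mcK)\to[0,1]$ equal to $1$ when $\|\psi\|_t\leq t^{-1/500}$ and to $0$ when $\|\psi\|_t\geq t^{-1/250}$. Let $\pi_t^\epsilon$ be the probability measure proportional to $\vartheta\,e^{-\widetilde V_t}$ times the Gaussian measure of covariance $Q_{t_0}-Q_t$. By \eqref{EqSmallField}, $\bbE_{\mathbf Q}[\vartheta(\psi_t)\mathbf 1_{\mathcal A}]\to1$ as $t\to0$. Hence the law of $\psi_t$ under $\mathbf Q$ is at total variation distance $o(1)$ from $\pi_t^\epsilon$. With \eqref{EqTestFunctions} we get, for any choice of cut-offs,
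\begin{equation}\label{EqApproximation}
\lim_{t\to0}\limsup_{\epsilon\to0}\big|\langle\Phi\rangle^{\epsilon,N}-\pi^\epsilon_t(\Phi)\big|=0.
\end{equation}

\step{Step 4 -- The continuum limit at fixed $t$.} By Lemma \ref{LemGreen} the kernels $Q_s$ and the functions $c_s$ converge as $\epsilon\to0$, for every $s>0$. By the bounds of Step 1, the Gaussian measure in $\pi_t^\epsilon$ and the fields $\zeta_{s,t}$ converge in law in $C^{1/4}(\mcK)$. By \eqref{EqGreen0} and the bound on $\Gamma_0-Q_t$, the coefficient $b-\int Q_t^3$ converges as well. The braces in $V^2_t$ then converge to
\begin{equation}\label{EqSunset}
\lim_{\kappa\to0}\bigg\{\Big(\frac{\log(1/\kappa)}{16\pi^2}-c_*\Big)\int g^2\psi^2-\iint_{|x-y|>\kappa\sqrt{z_xz_y}}Q_t(x,y)^3\,(g\psi)(x)(g\psi)(y)\bigg\}.
\end{equation}
Here the factor $z$ in the definition of $b$ cancels the factor $z$ in the radius of the excluded region. So $V^1_t,V^2_t$ and their gradients converge along any sequence of fields converging in $C^{1/4}(\mcK)$. The same holds for $V^3_t$, by dominated convergence in \eqref{EqV3}. As $\widetilde V_t$ is bounded on the support of $\vartheta$, the measures $\pi^\epsilon_t$ converge to a limit $\pi_t$. By \eqref{EqApproximation}, $\langle\Phi\rangle^{\epsilon,N}$ converges to $\lim_{t\to0}\pi_t(\Phi)$.

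It remains to write $\pi_t$ in terms of $\phi=z^{1/2}\psi$. The kernel $\mathsf Q_t=\sqrt{z_xz_y}\,Q_t$ is the Dirichlet Green function of $L_\bbH-\frac34+\frac1t$ on $D$. Since $|x-y|/\sqrt{z_xz_y}=2\sinh(d(x,y)/2)$, we have
$$
z_x\,c_t(x)=\lim_{y\to x}\Big\{\frac1{8\pi\sinh(d(x,y)/2)}-\mathsf Q_t(x,y)\Big\},
$$
and the domain of integration in \eqref{EqSunset} depends only on $d(x,y)$. In every term of $\widetilde V_t$ the powers of $z$ combine into $dV$, the coupling $\lambda\chi$ and the potential $N(\theta-1)$. So $\widetilde V_t$ and the Gaussian measure are built from the hyperbolic metric and the data of the padded model alone.

Finally, an isometry changes $\|\cdot\|_t$ by a bounded factor. So a cut-off whose transition takes place between $t^{-1/400}$ and $t^{-1/300}$ is mapped to a cut-off, for small $t$. With this choice the measure $\pi_t$ of the image data is the image of $\pi_t$. This proves Proposition \ref{PropUV}. \hfill$\square$

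\appendix
\section{Lattice Green functions}\label{SecAppendix}

We use the following classical facts on the simple random walk; see \cite{LL}. One has $\Gamma_0(x)=(4\pi|x|)^{-1}+O(\epsilon^2|x|^{-3})$. So there is a constant $c_*$ with
\begin{equation}\label{EqGreen0}
\int_{|x|\leq r}\Gamma_0^3=\frac{\log(r/\epsilon)}{16\pi^2}+c_*+o(1)\qquad\textrm{as }\epsilon/r\to0.
\end{equation}
For $T\leq\epsilon^{-2}$,
\begin{equation}\label{EqGreenT}
\Gamma_T(x)+(|x|+\epsilon)|\nabla\Gamma_T(x)|\leq K\frac{e^{-c\sqrt T|x|}}{|x|+\epsilon},\qquad0\leq\Gamma_0-\Gamma_T\leq K\sqrt T.
\end{equation}
For $T\geq\epsilon^{-2}$ one has $\Gamma_T(x)\leq KT^{-1}\epsilon^{-3}e^{-c|x|/\epsilon}$. At the centre of a ball of radius $R$, any lattice function satisfies $|\nabla u|\leq K(R^{-1}\sup|u|+R\sup|L_\epsilon u|)$.

\begin{lem}\label{LemGreen}
With the notation of Section \ref{SecUV}, for $x$ in a compact subset of $D$, $y\in D$ and $0<t\leq t_0$,
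$$
Q_t(x,y)+(|x-y|+\epsilon)|\nabla_xQ_t(x,y)|\leq K\frac t{r_t^2}\,\frac{e^{-c|x-y|/r_t}}{|x-y|+\epsilon},\qquad|\Gamma_0(x-y)-Q_t(x,y)|\leq\frac K{r_t}.
$$
The bound on $Q_t$ itself holds for all $x\in D$. For fixed $t$, the kernel $\Gamma_0-Q_t$ converges locally uniformly on $D\times D$ as $\epsilon\to0$, and $Q_t$ converges off the diagonal to the continuum Green function.
\end{lem}

\begin{proof}
The maximum principle gives $Q_t\leq\Gamma_{c/t}$, hence the bound on $Q_t$. For $t\leq\epsilon^2$ or $|x-y|\leq K\epsilon$, the gradient bound follows by taking differences. Otherwise use the interior estimate with $R=c\,(|x-y|\wedge r_t)$, noting that $|L_\epsilon Q_t|\leq KQ_t/t$ off the diagonal.

Let $Q_\infty\leq\Gamma_0$ be the Dirichlet Green function of $L_\epsilon$ on $D$. Then
$$
\Gamma_0-Q_t=(\Gamma_0-Q_\infty)+t^{-1}Q_\infty z^{-2}Q_t.
$$
The first term is discrete harmonic in each variable, and bounded when $x$ stays in a compact set. The second term is at most $K/r_t$, by the bound on $Q_t$. The invariance principle and the Feynman--Kac formula identify the limits of $Q_\infty$ and $Q_t$, and the gradient bounds make the convergence locally uniform off the diagonal. The convergence of $\Gamma_0-Q_t$ up to the diagonal follows from the last identity, by harmonicity for the first term and dominated convergence for the second.
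\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Aizenman} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86 (1982).

\bibitem{ADC} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021).

\bibitem{Ancona} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary. \emph{Ann. of Math.} 125 (1987).

\bibitem{B} I. Bailleul, Uniqueness of the $\Phi^4_3$ measures on closed Riemannian $3$-manifolds. arXiv preprint (2023).

\bibitem{BDFT} I. Bailleul, N.V. Dang, L. Ferdinand and T.D. T\^o, $\Phi^4_3$ measures on compact Riemannian $3$-manifolds. arXiv:2304.10185.

\bibitem{BG} N. Barashkov and M. Gubinelli, The $\Phi^4_3$ measure via Girsanov's theorem. \emph{Electron. J. Probab.} 26 (2021).

\bibitem{BD} R. Bauerschmidt and B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77 (2024).

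\bibitem{BBMS} M. Bertola, J. Bros, U. Moschella and R. Schaeffer, A general construction of conformal field theories from scalar anti-de Sitter quantum field theories. \emph{Nucl. Phys. B} 587 (2000).

\bibitem{BFS1} D. Brydges, J. Fr\"ohlich and A. Sokal, The random-walk representation of classical spin systems and correlation inequalities II. The skeleton inequalities. \emph{Comm. Math. Phys.} 91 (1983).

\bibitem{BFS2} D. Brydges, J. Fr\"ohlich and A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. \emph{Comm. Math. Phys.} 91 (1983).

\bibitem{BFSp} D. Brydges, J. Fr\"ohlich and T. Spencer, The random walk representation of classical spin systems and correlation inequalities. \emph{Comm. Math. Phys.} 83 (1982).

\bibitem{CCS} D. Carmi, R. Ciccone and S. Sukholuski, Closing the loop on $\Phi^4$ in AdS$_3$. arXiv:2606.06589.

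\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi and W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.

\bibitem{DF} D. D\"usedau and D. Freedman, Lehmann spectral representation for anti-de Sitter quantum field theory. \emph{Phys. Rev. D} 33 (1986).

\bibitem{DR} M. D\"utsch and K.-H. Rehren, Protecting the conformal symmetry via bulk renormalization on anti de Sitter space. arXiv:1003.5451.

\bibitem{FO} J. Feldman and K. Osterwalder, The Wightman axioms and the mass gap for weakly coupled $(\varphi^4)_3$ quantum field theories. \emph{Ann. Physics} 97 (1976).

\bibitem{FFS} R. Fern\'andez, J. Fr\"ohlich and A. Sokal, \emph{Random walks, critical phenomena, and triviality in quantum field theory}. Springer (1992).

\bibitem{GT1} H. Gottschalk and H. Thaler, AdS/CFT correspondence in the Euclidean context. arXiv:math-ph/0611006.

\bibitem{GT2} H. Gottschalk and H. Thaler, A comment on the infra-red problem in the AdS/CFT correspondence. arXiv:0709.4486.

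\bibitem{GT3} H. Gottschalk and H. Thaler, A triviality result in the AdS/CFT correspondence for Euclidean quantum fields with exponential interaction. arXiv:1210.0215.

\bibitem{GM} M. Gubinelli and S.-J. Meyer, The FBSDE approach to sine-Gordon up to $6\pi$. arXiv preprint (2024).

\bibitem{Hutchcroft} T. Hutchcroft, Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{LL} G. Lawler and V. Limic, \emph{Random walk: a modern introduction}. Cambridge University Press (2010).

\bibitem{Lieb} E. Lieb, A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77 (1980).

\bibitem{Park} Y.M. Park, Convergence of lattice approximations and infinite volume limit in the $(\lambda\phi^4-\sigma\phi^2-\tau\phi)_3$ field theory. \emph{J. Math. Phys.} 18 (1977).

\bibitem{Pol} J. Polchinski, Renormalization and effective Lagrangians. \emph{Nucl. Phys. B} 231 (1984).

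\bibitem{Simon} B. Simon, Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77 (1980).

\bibitem{SG} B. Simon and R. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.} 33 (1973).

\bibitem{Witten} E. Witten, Anti de Sitter space and holography. \emph{Adv. Theor. Math. Phys.} 2 (1998).

\bibitem{Wu} C.C. Wu, Ising models on hyperbolic graphs. \emph{J. Stat. Phys.} 85 (1996).

\bibitem{XS} W. Xiao and I. Sachs, The 2-dimensional dual of $\phi^4$ in AdS$_3$. arXiv:2602.05750.

\end{thebibliography}

\end{document}
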